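# Three Periods Identify Arbitrary State Dependence in Panel Logit Models with Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the number of periods needed to separate state dependence from fixed effects in a logit model does not depend on the form or the length of the state dependence. Given the initial state and a regressor with a sufficiently wide bounded range, three periods identify the index nonparametrically. The proof shows that the difference between two observationally equivalent indices obeys a maximum principle. In the AR($p$) model, $p+3$ waves therefore suffice, even with unrestricted time effects, whereas moment conditions valid at all covariate values require $2p+2$. The result extends to average effects of past choices and to multinomial models of brand loyalty. Two periods do not suffice. With three, we construct an estimator that converges at rate $n^{-1/3}$ for any number of regressors, and we prove that this rate is minimax.

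## 1 Introduction

Panel logit models with fixed effects are a standard way to ask whether persistence in choices is caused by past choices or by permanent differences between individuals (Heckman, 1981). The mechanisms behind state dependence, such as habits, experience and duration effects, usually have long memory. Identification theory, by contrast, asks for longer panels as lags are added. With $p$ lags, the moment conditions from functional differencing (Bonhomme, 2012; Honoré and Weidner, 2025; Dano, 2023) require $T\ge p+2$ periods after the $p$ initial ones. Dano (2023) shows that shorter panels have none at generic covariate values.

Dobronyi, Gu, Kim and Russell (2021, DGKR hereafter) showed that these equalities do not exhaust the model. Through a link to the truncated moment problem, they found inequality restrictions that yield bounds even when no equalities exist. This raises the question of how much the inequalities can deliver.

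In this paper we show that they deliver point identification from three periods, whatever the length of memory. The index may be any continuous function of the covariates and of a state that summarizes past choices. The fixed effect may depend arbitrarily on the covariates and the initial state, provided choice probabilities stay away from zero. For AR($p$) models we also allow unrestricted time effects. We then show that two periods are not enough, and we determine the best rate of estimation with three.

The argument has two steps. First, at suitable covariate values the third outcome can be used to undo the effect of the first outcome on the second. Second, the resulting restriction makes the difference between two observationally equivalent indices a weighted average of its values at later states. The weights depend on the unknown heterogeneity, but they are positive. A function with this property must be constant.

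Our approach descends from the matching idea of Honoré and Kyriazidou (2000), which D'Addio and Honoré (2010) extended to second-order dependence. The closest result is in an early arXiv version of Honoré and Weidner (2025), which studies $T=3$ with equal covariates in the last two periods. It identifies the AR(2) model, but for $p\ge3$ only the slope and the first and last lag coefficients. We match an index across different histories instead of matching covariates.

The algebraic identity in our first step is not new. It underlies the transformations of Kitazawa (2022) and the transition functions of Dano (2023), and our moment function reduces to one of Honoré and Weidner's in a special case. Our contribution is the maximum principle and its consequences.

Other work treats long memory under other assumptions. Aguirregabiria, Gu and Luo (2021) identify duration dependence through sufficient statistics. Heckman and Navarro (2007) allow general histories, using independent heterogeneity and identification at infinity. Dano, Honoré and Weidner (2026) study multinomial models with one lag.

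Section 2 gives the model and an example, Section 3 the identification results, and Section 4 the results on estimation. Section 5 concludes. Proofs are in the Appendix.

## 2 Methodology

### 2.1 Main Assumptions and Examples

Let $\Lambda(a)=e^a/(1+e^a)$. For $t=1,\dots,T$,
$$
Y_t=1\{\alpha+u(S_t,X_t)\ge\epsilon_t\},\qquad S_{t+1}=\sigma(S_t,Y_t). \tag{1}
$$
The state $S_t$ lies in $\mathcal S$ and the covariates $X_t$ lie in $\mathcal X$. The rule $\sigma$ is known and the index $u$ is unknown. We observe $Y=(Y_1,\dots,Y_T)$ and $W=(S_1,X_1,\dots,X_T)$. The shocks are i.i.d. standard logistic and independent of $(W,\alpha)$. We write $Q(\cdot\mid w)$ for the unknown distribution of $\alpha$ given $W=w$, and $sh$ for the state reached from $s$ after a string of choices $h$. Thus $s10=\sigma(\sigma(s,1),0)$.

**Example 1 (AR($p$)).** The state is $s=(y_{t-1},\dots,y_{t-p})$, and $u(s,x)=x^\top\gamma+\sum_{l=1}^p\beta_l s_l$.

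**Example 2 (Duration and occurrence dependence).** The state records the last choice and the length of the current spell, or the number of past ones, top-coded at any level.

**Example 3 (Habits).** The state is a stock $S_{t+1}=\rho S_t+(1-\rho)Y_t\in[0,1]$ with known $\rho\in(0,1)$. If all past choices are observed, the state can instead be the whole history in $\{0,1\}^{\mathbb N}$. Continuity of $u$ then says only that memory fades.

Let $p(y\mid w)=P(Y=y\mid W=w)$. Call $E\subseteq\mathcal S$ *invariant* if $s\in E$ implies $s0,s1\in E$.

**Assumption 2.1.** (i) $\mathcal S$ and $\mathcal X$ are compact metric spaces, and $u$, $\sigma(\cdot,0)$ and $\sigma(\cdot,1)$ are continuous. (ii) Any two nonempty closed invariant sets intersect. (iii) For some $\eta>0$, $p(y\mid W)\ge\eta$ a.s. for all $y$.

Part (ii) holds in all three examples, because a long run of identical choices drives every state to the same limit. Part (iii) holds whenever $Q(\cdot\mid w)$ gives some fixed bounded interval a probability bounded away from zero. We assume no smoothness of $Q$ in $w$.

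**Definition 2.1.** The identified set $\mathcal U_I(P)$ consists of all continuous $v:\mathcal S\times\mathcal X\to\mathbb R$ that, together with some conditional distribution of $\alpha$, generate $p(\cdot\mid W)$ a.s. through (1).

Fix $w=(s,x_1,\dots,x_T)$. Each history $h$ of length $t-1<T$ has an index $u_h=u(sh,x_t)$. For $T=3$ these are
$$
u_\varnothing=u(s,x_1),\qquad u_i=u(si,x_2),\qquad u_{ij}=u(sij,x_3),\qquad i,j\in\{0,1\}.
$$
Two histories are *separated* if neither extends the other. A *collision* at $w$ is a separated pair with equal indices. We require one collision for each state.

**Assumption 2.2.** For each $s\in\mathcal S$ there are $x_2(s),x_3(s)\in\mathcal X$ such that:

1. $(s,x_1,x_2(s),x_3(s))$ is in the support of $(S_1,X_1,X_2,X_3)$ for every $x_1\in\mathcal X$;
2. at these points $u_{1j}=u_0$, where $j=1\{u_1\ge u_0\}$.

With support $\mathcal S\times\mathcal X^3$, it suffices that the ranges $u(s,\mathcal X)$, $s\in\mathcal S$, have a point in common. If $u(s,x)=\phi(x)+g(s)$, it suffices that $\phi(\mathcal X)$ contain an interval of length $\operatorname{osc}g=\max g-\min g$. The assumption concerns only the true index.

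### 2.2 An Example of the Methodology: The AR($p$) Model with $T=3$

Suppose $\beta_1>0$, so that choosing $Y_1=1$ raises the second-period index from $u_0$ to $u_1=u_0+\beta_1$. Consider covariates for which $u_{11}=u_0$. This is a single linear restriction on $x_3-x_2$.

For individuals with $Y_1=1$, modify the second outcome as follows. If $(Y_2,Y_3)=(1,0)$, reset $Y_2$ to zero with probability $1-e^{-\beta_1}$. Otherwise leave it alone. For all real $a$ and $b$,
$$
\Lambda(a+b)\left\{\Lambda(a)+e^{-b}(1-\Lambda(a))\right\}=\Lambda(a). \tag{2}
$$
Taking $a=\alpha+u_0$ and $b=\beta_1$ shows that the modified outcome equals one with probability $\Lambda(\alpha+u_0)$, exactly as if $Y_1$ had been zero. The first two outcomes now follow the static model of Rasch (1960), in which $\alpha$ can be eliminated.

In general, for $j\in\{0,1\}$, put $\lambda=\exp\{(1-2j)(u_1-u_0)\}$ and
$$
Y^*=Y_2+(1-\lambda)1\{Y_2=j\}(Y_3-j),\qquad
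m_u=e^{u_\varnothing-u_0}(1-Y_1)Y_2-Y_1(1-Y^*). \tag{3}
$$
Lemma A.1 shows that $E[m_u\mid W,\alpha]$ has the sign of $(1-\lambda)(u_{1j}-u_0)$. This is a moment inequality at every $w$, and it becomes an equality at a collision.

One equation per state, with unknown weights on $\alpha$, may seem too little to determine a function. It is enough because the collision leaves $x_1$ free, and because each state leads to others.

## 3 General Results

### 3.1 Identification

The key step is a mean value property. We state it for general systems of indices so that it covers time effects.

**Lemma 3.1.** *Let $T=3$. Let $(u_h(w))_h$ and $(v_h(w))_h$ be continuous in $w$, and suppose both generate the same choice probabilities, which satisfy Assumption 2.1(iii). Put $\delta_h=v_h-u_h$. If $u_{ij}=u_{1-i}$ at a point in the support of $W$, then there are $a_0,a_1,a_2>0$ such that, at this point,*
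$$
a_0(\delta_0-\delta_\varnothing)+a_1(\delta_1-\delta_\varnothing)+a_2(-1)^{i+j}(u_1-u_0)(\delta_{ij}-\delta_\varnothing)=0. \tag{4}
$$

At the collision in Assumption 2.2, the last coefficient is $a_2|u_1-u_0|\ge0$. Hence $\delta_\varnothing$ is a weighted average of later values of $\delta$. This yields our main result.

**Theorem 3.1.** *Suppose $T\ge3$ and Assumptions 2.1 and 2.2 hold. Then $\mathcal U_I(P)=\{u+c:c\in\mathbb R\}$.*

The constant is absorbed by $\alpha$, so this is point identification. It covers any lag length, any interactions among lags, and any interactions between lags and covariates.

With time effects, the three terms in (4) receive different unknown shifts. We handle this by combining all four collisions between the second and third periods. Their signs $(-1)^{i+j}$ cancel the third period whenever the last two choices do not interact.

**Theorem 3.2.** *Let $T=3$. Consider the model in which the period-$t$ index is $\phi(X_t)+g(S_t)+\tau_t$, where $\phi$ and $g$ are continuous, $\tau_1=0$, and*
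$$
g(s00)+g(s11)=g(s01)+g(s10)\quad\text{for all }s. \tag{5}
$$
*Suppose Assumption 2.1 holds, $W$ has support $\mathcal S\times\mathcal X^3$, and $\phi(\mathcal X)$ contains an interval of length $2(\operatorname{osc}g+|\tau_3-\tau_2|)$. Then $\tau_2$ and $\tau_3$ are identified, and $\phi$ and $g$ are identified up to additive constants.*

**Example 1 (continued).** Let $W$ have support $\mathcal S\times\mathcal X^3$, where $\mathcal X$ is the product of an interval of length $L$ and a compact set, and is not contained in a hyperplane. The remaining regressors may be discrete. If $L|\gamma_1|\ge\sum_l|\beta_l|$, then $(\beta,\gamma)$ is identified from $p+3$ waves. Condition (5) holds automatically, so time dummies are also identified if $L|\gamma_1|\ge2(\sum_l|\beta_l|+|\tau_3-\tau_2|)$.

DGKR name multidimensional fixed effects as an open direction. Our argument covers loyalty models in the tradition of Guadagni and Little (1983). There is an outside option $0$ with weight one. Each brand $\ell=1,\dots,J$ has weight $\exp\{\alpha_\ell+u_\ell(S_{\ell t},X_{\ell t})\}$, and choice probabilities are proportional to the weights. States follow $S_{\ell,t+1}=\sigma(S_{\ell t},1\{Y_t=\ell\})$. The vector $W$ collects all initial states and covariates, and $(\alpha_1,\dots,\alpha_J)$ may depend on it arbitrarily.

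**Theorem 3.3.** *In this model let $T=3$ and let $W$ have support $(\mathcal S\times\mathcal X^3)^J$. Suppose Assumption 2.1 holds, with (iii) applying to all choice paths, and some state satisfies $s^\circ0=s^\circ$. If $u_k$ satisfies Assumption 2.2, then $u_k$ is identified up to a constant.*

### 3.2 Identification of Functionals of Unobserved Heterogeneity

We return to model (1). For a history $h$ of length $t-1<T$, let
$$
\Psi_h(w)=E[\Lambda(\alpha+u_h)\mid W=w].
$$
This is the probability that $Y_t=1$ if the first $t-1$ choices were set to $h$. Differences between the $\Psi_h$ are average causal effects of past choices.

**Proposition 3.1.** *For each $h$ there is a bounded function $\Phi_h(Y,W)$, depending on $u$ only through differences of indices, such that $E[\Phi_h\mid W,\alpha]=\Lambda(\alpha+u_h)$. Under the conditions of Theorem 3.1, every $\Psi_h$ is therefore point identified.*

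The functions $\Phi_h$ are Dano's (2023) transition functions, adapted to general histories. The proposition extends the identification of average effects in Aguirregabiria and Carro (2024) and Dano (2023) to arbitrary memory.

### 3.3 Connections with Functional Differencing

Let $N=2^T$, $A=e^\alpha$ and $\xi_h=e^{u_h}$. Following DGKR, write the vector of path probabilities given $(w,\alpha)$ as
$$
f(w,\alpha)=\kappa(w,\alpha)\,G(w)\,(1,A,\dots,A^{N-1})^\top,\qquad \kappa^{-1}=\prod_h(1+\xi_hA).
$$
The product runs over the $N-1$ histories of length less than $T$, so $G(w)$ is square. DGKR show that functional differencing recovers the left null space of $G(w)$.

Call the heterogeneity *rich* if $Q(\cdot\mid W)\ge Q_0$ a.s. for some finite measure $Q_0$ whose support is compact and has at least $N$ points. A conditional density bounded below on an interval is an example.

**Theorem 3.4.** *(i) For nonnegative integers $n_h$ that depend only on $T$,*
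$$
|\det G(w)|=\prod_h\xi_h^{n_h}\prod_{\{h,h'\}\text{ separated}}|\xi_h-\xi_{h'}|.
$$
*Thus a nontrivial moment equality exists at $w$ if and only if there is a collision at $w$.*

*(ii) Suppose Assumption 2.1(i) holds, the heterogeneity is rich, and there is no collision in the support of $W$. Then $\mathcal U_I(P)$ contains a sup-norm neighborhood of $u$. In particular, this holds for $T=2$ whenever $u(s0,x)\ne u(s1,x)$ for all $(s,x)$.*

Part (ii) shows that three periods are the minimum.

Part (i) shows where identification comes from. Take Example 1 with $3\le T\le p+1$, generic $\beta$, $\gamma\neq0$ and continuously distributed covariates. Collisions then have probability zero, so $G(W)$ is a.s. invertible and functional differencing gives no restriction. In DGKR's sharp characterization, all the identifying content lies in the semidefinite constraints. Theorem 3.1 says that these constraints reduce the identified set to a point.

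## 4 Estimation

Let $\mathcal S$ be finite, $\mathcal X=[-1,1]^d$ and $u_\theta(s,x)=x^\top\gamma+g(s)$. The parameter $\theta=(\gamma,g)$ lies in a compact set $\Theta$, and $g$ is normalized to zero at one state. This includes Example 1 and its fully interacted version. Let $j=1\{g(s1)\ge g(s0)\}$, let $m_\theta$ be the function (3) for this $j$, and put
$$
z_\theta(w)=u_{1j}-u_0=(x_3-x_2)^\top\gamma+g(s1j)-g(s0).
$$

**Assumption 4.1.** (i) The sample is i.i.d., and $W$ has a density between $\eta$ and $1/\eta$ on $\mathcal S\times\mathcal X^T$. (ii) For every $\theta\in\Theta$, $|\gamma_1|\ge\eta$, and for each $s$ the function $z_\theta$ vanishes at some $(x_2,x_3)\in[-1+\eta,1-\eta]^{2d}$.

Fix $T\ge3$. Let $\mathcal P$ be the class of distributions generated by some $\theta\in\Theta$ that satisfy Assumptions 2.1 and 4.1 with a given $\eta$. Constants $c,C>0$ may change from line to line.

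### 4.1 Rate of Convergence

Let $b_n=n^{-1/3}$ and
$$
D_n(\theta)=\max_{s}\sup_{R}\left|\frac1{nb_n}\sum_{i=1}^n m_\theta(Y_i,W_i)\,1\{S_{i1}=s,\ X_{i1}\in R,\ |z_\theta(W_i)|\le b_n\}\right|,
$$
where $R$ ranges over rectangles in $\mathcal X$. Let $\hat\theta$ satisfy $D_n(\hat\theta)\le\inf_\Theta D_n+b_n$.

**Theorem 4.1.** *There is a constant $C$ such that, for all $n$, all $K\ge1$ and all $P\in\mathcal P$ with parameter $\theta_0$,*
$$
P\left(|\hat\theta-\theta_0|>Kn^{-1/3}\right)\le CK^{-1/2}.
$$

The exponent depends on neither the lag length nor the number of regressors, although $C$ does. It is the rate of Kim and Pollard (1990). As in Manski (1987), the information is concentrated where a conditional moment changes sign.

### 4.2 A Lower Bound

**Theorem 4.2.** *Let $P\in\mathcal P$ have parameter $\theta$, rich heterogeneity, and $p(y\mid W)\ge2\eta$ a.s. Suppose $g(sh)\ne g(sh')$ for all $s$ and all distinct $h,h'$ of equal length less than $T$. Put $\varepsilon_n=(n\log^{T-2}n)^{-1/3}$. If $T=3$ and, for each $s$, the four numbers $g(si')-g(sij)$ with $i'=1-i$ are distinct, put $\varepsilon_n=n^{-1/3}$ instead.*

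*There is $c>0$ such that the following holds for all $n\ge3$. For every $\theta'\in\Theta$ with $|\theta'-\theta|\le c\varepsilon_n$, some $P'\in\mathcal P$ with parameter $\theta'$ satisfies $\|P^n-P'^n\|_{TV}\le1/2$.*

Any estimator therefore errs by at least $|\theta'-\theta|/2$, with probability at least $1/4$, under $P$ or under $P'$. In Example 1 the conditions on $g$ hold for almost every $\beta$ when $T\le p+1$. For $p\ge2$, and $\Theta$ with interior points in the AR($p$) family, we obtain the following picture.

| Periods after the initial conditions | AR($p$) parameters |
|---|---|
| $T=2$ | Not point identified |
| $T=3$ | Point identified, minimax rate $n^{-1/3}$ |
| $4\le T\le p+1$ | Point identified, minimax rate $n^{-1/3}$ up to logarithms |
| $T\ge p+2$ | Moment equalities at all covariate values (Honoré and Weidner, 2025; Dano, 2023) |

## 5 Conclusion

In logit models with fixed effects, long memory does not call for a long panel. Three periods identify the index nonparametrically, through the inequality restrictions that functional differencing leaves out. Longer panels improve the rate of estimation.

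Our results need an observed initial state, strictly exogenous covariates, and covariate variation wide enough to offset the state dependence. We have not determined whether (5) can be dropped from Theorem 3.2, the exact logarithmic factor for $T\ge4$, or the limit distribution of $\hat\theta$.

## Appendix: Proofs

Define
$$
q(a,b)=\begin{cases}a\{\lambda+(1-\lambda)b\},&j=1,\\ a+(1-\lambda)(1-a)b,&j=0.\end{cases}
$$
On $[0,1]^2$, $\partial_aq$ lies between $1$ and $\lambda$. Also, $\partial_bq$ equals $(1-\lambda)a$ if $j=1$ and $(1-\lambda)(1-a)$ if $j=0$.

**Lemma A.1.** *Construct $m_u$ from $u$, and let $\bar m(\alpha)$ be its mean given $(w,\alpha)$ when the outcomes are generated by $v=u+\delta$. For any real $\mu$, put $\pi_h=\Lambda(\alpha+u_h+\delta_h)$ and $\bar\pi_h=\Lambda(\alpha+u_h+\mu)$. Then*
$$
\begin{aligned}
\bar m(\alpha)={}&(e^{\mu-\delta_\varnothing}-1)\pi_\varnothing(1-\bar\pi_0)+\pi_\varnothing\{q(\bar\pi_1,\bar\pi_{1j})-q(\bar\pi_1,\bar\pi_0)\}\\
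&+e^{u_\varnothing-u_0}(1-\pi_\varnothing)(\pi_0-\bar\pi_0)+\pi_\varnothing\{q(\pi_1,\pi_{1j})-q(\bar\pi_1,\bar\pi_{1j})\}.
\end{aligned}\tag{6}
$$
*If $v=u$, then $\bar m(\alpha)$ has the sign of $(1-\lambda)(u_{1j}-u_0)$.*

*Proof.* Given $Y_1=1$, the mean of $Y^*$ is $q(\pi_1,\pi_{1j})$. Hence
$$
\bar m=e^{u_\varnothing-u_0}(1-\pi_\varnothing)\pi_0-\pi_\varnothing\{1-q(\pi_1,\pi_{1j})\}.
$$
We have $q(\bar\pi_1,\bar\pi_0)=\bar\pi_0$. For $j=1$ this is (2) with $a=\alpha+u_0+\mu$ and $b=u_1-u_0$. For $j=0$ it is (2) with both signs reversed. Comparing odds gives
$$
e^{u_\varnothing-u_0}(1-\pi_\varnothing)\bar\pi_0=e^{\mu-\delta_\varnothing}\pi_\varnothing(1-\bar\pi_0).
$$
Substituting these two identities into the right side of (6) returns $\bar m$. If $v=u$ and $\mu=0$, only the second term of (6) remains. ∎

**Proof of Lemma 3.1.** Replacing $(Y,\alpha,u,v)$ by $(1-Y,-\alpha,-u,-v)$ sends $(i,j)$ to $(1-i,1-j)$ and leaves (4) unchanged. So assume $i=1$, and let $w$ be the given point.

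The function $m_u$ vanishes outside $\mathcal J=\{010,011,100,101,110\}$. Let $f_{\mathcal J}(w,\alpha;v)$ be the vector of probabilities of these five paths under $v$. It tends to zero as $\alpha\to\pm\infty$. Hence
$$
\mathcal K(w,v)=\left\{\int f_{\mathcal J}(w,\alpha;v)\,d\nu(\alpha):\ \nu\ge0,\ \nu(\mathbb R)\le1\right\}
$$
is the convex hull of a compact set, and so is compact.

Since $w$ is in the support, there are points $w_n\to w$ at which both models generate $p(\cdot\mid w_n)$ and Assumption 2.1(iii) holds. Along a subsequence, $p_{\mathcal J}(w_n)$ converges to some $\bar p\neq0$. The path probabilities are continuous in $w$ uniformly in $\alpha$, so $\bar p\in\mathcal K(w,u)\cap\mathcal K(w,v)$.

Because $\bar p\in\mathcal K(w,u)$ and $u_{1j}=u_0$, Lemma A.1 gives $\sum_{y\in\mathcal J}m_u(y)\bar p(y)=0$. Because $\bar p\in\mathcal K(w,v)$, it follows that $\int\bar m\,d\nu=0$ for a nonzero finite measure $\nu$ on $\mathbb R$.

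Now take $\mu=\delta_\varnothing$ in (6). The first two terms vanish. Each $\pi_h-\bar\pi_h$ equals $\delta_h-\delta_\varnothing$ times an average of $\Lambda'$. The formulas for the derivatives of $q$ then give
$$
\bar m(\alpha)=e_0(\alpha)(\delta_0-\delta_\varnothing)+e_1(\alpha)(\delta_1-\delta_\varnothing)+(1-\lambda)e_2(\alpha)(\delta_{1j}-\delta_\varnothing),
$$
where $e_0,e_1,e_2$ are bounded, continuous and strictly positive. Integrate against $\nu$, and note that $1-\lambda$ has the sign of $(-1)^{1+j}(u_1-u_0)$. ∎

**Proof of Theorem 3.1.** Discarding periods after the third preserves the model and Assumption 2.1, so let $T=3$. Clearly $u+c\in\mathcal U_I(P)$.

Let $v\in\mathcal U_I(P)$ and $\delta=v-u$. Let $\mu_+$ and $\mu_-$ be the maximum and minimum of $\delta$ on $\mathcal S\times\mathcal X$. The sets
$$
E_\pm=\{s:\ \delta(s,x)=\mu_\pm\text{ for some }x\}
$$
are nonempty and closed.

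Let $s\in E_+$ and $\delta(s,x_1)=\mu_+$. Apply Lemma 3.1 at $(s,x_1,x_2(s),x_3(s))$. All three terms in (4) are nonpositive, so all vanish. Thus
$$
\delta(s0,x_2(s))=\delta(s1,x_2(s))=\mu_+,
$$
and $E_+$ is invariant. The same argument applies to $E_-$ with $\mu_-$. By Assumption 2.1(ii), some $s$ lies in both sets. Then $\mu_+=\delta(s0,x_2(s))=\mu_-$, so $\delta$ is constant. ∎

**Proof of Theorem 3.2.** Let $u=\phi+g$. Consider an observationally equivalent structure of the same form, with index $u+\delta$ and time effects $\tau_t+\Delta_t$. Define $\mu_\pm$ and $E_\pm$ as above.

Choose $x_3$ so that $\phi(x_3)$ is the midpoint of the interval in the statement. For each $s$ and $(i,j)$, we can then choose $x_2^{ij}(s)$ so that the indices of the histories $ij$ and $1-i$, including time effects, coincide. At all four points, $u_1-u_0$ equals $\omega(s)=g(s1)-g(s0)$.

Suppose $\Delta_2\ge0$, and let $\delta(s,x_1)=\mu_-$. Dividing (4) by $a_2$ gives, for each $(i,j)$,
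$$
\sum_{y=0}^1a_y^{ij}\left\{\delta(sy,x_2^{ij}(s))+\Delta_2-\mu_-\right\}+(-1)^{i+j}\omega(s)\left\{\delta(sij,x_3)+\Delta_3-\mu_-\right\}=0,
$$
with $a_y^{ij}>0$. Sum over $(i,j)$. The last terms cancel, because both structures satisfy (5). The remaining terms are nonnegative, so all vanish. Hence $\Delta_2=0$ and $\delta(sy,x_2^{11}(s))=\mu_-$ for $y=0,1$.

If $\Delta_2\le0$, the same argument applies at a maximizer of $\delta$. So $\Delta_2=0$ in either case, and both conclusions hold. As in Theorem 3.1, $E_+$ and $E_-$ are invariant, they intersect, and $\delta$ is constant.

The display now reduces to $\omega(s)\Delta_3=0$ for all $s$. This gives $\Delta_3=0$ unless $\omega\equiv0$. In that case the two third-period indices that can follow $Y_1=0$ are equal, so
$$
p(001\mid w)/p(010\mid w)=\exp\{u(s00,x_3)+\tau_3-u(s0,x_2)-\tau_2\}.
$$
This identifies $\tau_3$. ∎

**Proof of Theorem 3.3.** It suffices to establish (4), with $i=1$, for the indices of brand $k$. The proof of Theorem 3.1 then applies unchanged.

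Work at points where every other brand has $S_{\ell1}=s^\circ$ and $X_{\ell2}=X_{\ell3}$. Consider any structure, with index $v_\ell$ for brand $\ell$. As long as only $0$ and $k$ have been chosen, the alternatives other than $k$ have the same total weight $H\ge1$ in periods 2 and 3. Let $H_1\geq 1$ be their total weight in period 1. Put
$$
\alpha'=\alpha_k-\log H,\qquad
\varrho=\frac{1+e^{\alpha'+v_k(s,x_1)}}{H_1+e^{\alpha_k+v_k(s,x_1)}}\in(0,1].
$$
Associate the binary paths $010,011,100,101,110$ with the events
$$
(0,k,\text{not }k),\quad(0,k,k),\quad(k,0,\text{not }k),\quad(k,0,k),\quad(k,k,0).
$$
Multiplying the one-period probabilities shows that these five events have probability vector $\varrho f_{\mathcal J}(w,\alpha';v_k)$. For example, write $\pi_\varnothing,\pi_1,\pi_{11}$ for the binary probabilities at $\alpha'$. The last event has probability
$$
\frac{e^{\alpha_k+v_k(s,x_1)}}{H_1+e^{\alpha_k+v_k(s,x_1)}}\cdot\pi_1\cdot\frac{1-\pi_{11}}{H}=\varrho\,\pi_\varnothing\pi_1(1-\pi_{11}).
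$$
Every mixture of these vectors lies in $\mathcal K(w,v_k)$. Multinomial path probabilities are also continuous in $w$ uniformly in the fixed effects. The proof of Lemma 3.1 therefore applies to these five events. ∎

**Proof of Proposition 3.1.** Let $h=(h_1,\dots,h_{t-1})$ and $\Phi^t=Y_t$. For $r=t-1,\dots,1$, put $b=u_{h_1\cdots h_{r-1}}-u_h$ and define
$$
\begin{aligned}
\Phi^r&=Y_r\{\Phi^{r+1}+e^{-b}(1-\Phi^{r+1})\}&&\text{if }h_r=1,\\
1-\Phi^r&=(1-Y_r)\{1-\Phi^{r+1}+e^{b}\Phi^{r+1}\}&&\text{if }h_r=0.
\end{aligned}
$$
By (2) and backward induction, $\Phi^r$ has mean $\Lambda(\alpha+u_h)$ given $W$, $\alpha$ and $(Y_1,\dots,Y_{r-1})=(h_1,\dots,h_{r-1})$. Take $\Phi_h=\Phi^1$. ∎

**Lemma A.2.** *Suppose Assumption 2.1(i) holds and the heterogeneity is rich. There are $c,C>0$ with the following property. If $v$ is continuous and $\|v-u\|_\infty\le\varepsilon\le1$, then $v$ and some conditional distribution $Q'$ generate probabilities $p'$ such that $|p'-p|\le C\varepsilon$, and $p'(\cdot\mid w)=p(\cdot\mid w)$ whenever $\|G(w)^{-1}\|\le c/\varepsilon$.*

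*Proof.* Let a subscript $v$ denote objects computed from $v$. Put
$$
e(w)=p(\cdot\mid w)-\int f_v(w,\alpha)\,dQ(\alpha\mid w).
$$
Then $|e|\le C\varepsilon$, the entries of $e$ sum to zero, and $\|G_v-G\|\le C\varepsilon$. Where $G$ is singular or $\|G^{-1}\|>c/\varepsilon$, take $Q'=Q$.

Elsewhere, $\|G_v^{-1}\|\le2c/\varepsilon$ if $c$ is small. Let $\mathbf a=(1,A,\dots,A^{N-1})^\top$. The matrix $\Omega=\int\mathbf a\mathbf a^\top dQ_0$ is positive definite. Put
$$
\psi(\alpha)=\kappa_v(w,\alpha)^{-1}\,\mathbf a^\top\Omega^{-1}G_v^{-1}e(w).
$$
Then $\int f_v\psi\,dQ_0=e$. Summing the entries gives $\int\psi\,dQ_0=0$. For small $c$ we have $|\psi|\le1$ on the support of $Q_0$. Hence $dQ'=dQ+\psi\,dQ_0$ is a probability measure, measurable in $w$, that generates $p(\cdot\mid w)$. ∎

**Proof of Theorem 3.4.** (i) We use induction on $T$. For $T=1$, $\det G=\xi_\varnothing$.

For $T>1$, let $G_y$ be the matrix of the $(T-1)$-period model that follows $Y_1=y$. Let $F_y=\prod(1+\xi_hA)$, the product being over histories that begin with $y$. Then
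$$
G=\operatorname{diag}(G_0,\xi_\varnothing G_1)\,\Sigma,
$$
where the rows of $\Sigma$ are the coefficients of $A^rF_1$ and of $A^{r+1}F_0$ for $0\le r<N/2$. Thus $\Sigma$ is the Sylvester matrix of the two binary forms
$$
Z\prod_{h'_1=1}(Z+\xi_{h'}A)\qquad\text{and}\qquad A\prod_{h_1=0}(Z+\xi_hA).
$$
The resultant is multiplicative over linear factors, so
$$
|\det\Sigma|=\prod_{h_1=0}\xi_h\prod_{h_1=0,\,h'_1=1}|\xi_h-\xi_{h'}|.
$$
Every other separated pair shares its first choice, and so appears in $\det G_0$ or $\det G_1$.

(ii) By (i) and compactness, $\|G(w)^{-1}\|$ is bounded on the support of $W$. Apply Lemma A.2 with $\varepsilon$ small. For $T=2$, the only separated pair is $\{0,1\}$. ∎

**Proof of Theorem 4.1.** Constants are uniform over $\mathcal P$. Since $\Theta$ is bounded, we may assume $n$ is large. Let $D$ be the population version of $D_n$, and let $B$ bound $|u_\theta|$ on $\Theta$.

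*Step 1: a quantitative maximum principle.* Fix $\theta$ and let $\delta=u_{\theta_0}-u_\theta=x^\top\Delta\gamma+\Delta g(s)$. Apply (6) with $u=u_\theta$, $v=u_{\theta_0}$ and $\mu=\mu_+=\max\delta$.

Here $e^{-2B}\le\lambda\le1$. The first term of (6) is at most $e^{\mu_+-\delta_\varnothing}-1$. The second is at most $|z_\theta|/4$ in absolute value. The last two sum to at most
$$
-e^{-2B}\{(1-\pi_\varnothing)(\bar\pi_0-\pi_0)+\pi_\varnothing(\bar\pi_1-\pi_1)\}.
$$
For $a'\ge a$ we have $\Lambda(a')-\Lambda(a)=\Lambda(a')(1-\Lambda(a))(1-e^{a-a'})$. Therefore
$$
|\bar\pi_h-\pi_h|\ge\pi_h(1-\pi_h)(1-e^{-|\mu-\delta_h|}).
$$
Moreover, $(1-\pi_\varnothing)\pi_0(1-\pi_0)$ and $\pi_\varnothing\pi_1(1-\pi_1)$ are at least $e^{-2B}$ times the probabilities of the paths $010$ and $110$, respectively. Integrating over $\alpha$ and using Assumption 2.1(iii) gives
$$
E[m_\theta\mid W]\le C(\mu_+-\delta_\varnothing)+|z_\theta|/4-c\{(\mu_+-\delta_0)+(\mu_+-\delta_1)\}. \tag{7}
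$$
With $\mu=\mu_-=\min\delta$, the same calculation bounds $-E[m_\theta\mid W]$ by the right side of (7), with $\delta_h-\mu_-$ in place of $\mu_+-\delta_h$. At $\theta=\theta_0$, these bounds give $D(\theta_0)\le Cb_n$.

*Step 2: separation.* Let $a(s)=\max\Delta g-\Delta g(s)$. Let $R$ be the cube of side $\rho\leq 1$ at a corner of $\mathcal X$ that maximizes $x^\top\Delta\gamma$. Consider the event
$$
\{S_1=s,\ X_1\in R,\ |z_\theta|\le b_n\}.
$$
It has probability at most $C\rho^db_n$, and on it $\mu_+-\delta_\varnothing\le a(s)+\rho\|\Delta\gamma\|_1$.

Restrict $x_2$ and the last $d-1$ coordinates of $x_3$ to a small cube, of fixed size, around the point in Assumption 4.1(ii). The condition $|z_\theta|\le b_n$ then holds for the first coordinate of $x_3$ in a subinterval of $[-1,1]$ of length at least $cb_n$. We obtain a sub-event of probability at least $c\rho^db_n$ on which $\|X_2\|_\infty\le1-\eta/2$. On this sub-event,
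$$
\mu_+-\delta_y\ge a(sy)+(\eta/2)\|\Delta\gamma\|_1,\qquad y=0,1.
$$
Integrating (7) over the event gives
$$
-\rho^{-d}D(\theta)\le C\{a(s)+\rho\|\Delta\gamma\|_1+b_n\}-c\{a(s0)+a(s1)+\|\Delta\gamma\|_1\},
$$
with constants free of $\rho$. Fixing $\rho$ small enough, we get, for every $s$,
$$
a(s0)+a(s1)+\|\Delta\gamma\|_1\le C\{a(s)+b_n+D(\theta)\}.
$$
Start from a state with $a(s)=0$ and iterate at most $|\mathcal S|$ times. This bounds $\|\Delta\gamma\|_1$, and $a$ at every reachable state, by $C\{b_n+D(\theta)\}$. The same bound holds for $\Delta g-\min\Delta g$ at every state reachable from a minimizer of $\Delta g$. The two sets of reachable states are invariant, so they intersect. Adding the two bounds at a common state bounds $\operatorname{osc}\Delta g$. Given the normalization of $g$,
$$
D(\theta)\ge c|\theta-\theta_0|-Cb_n\quad\text{for all }\theta\in\Theta. \tag{8}
$$

*Step 3: sampling error.* For $r\ge b_n$, let $Z_r=\sup_{|\theta-\theta_0|\le r}|D_n(\theta)-D(\theta)|$. We use the following consequence of Theorem 2.14.1 of van der Vaart and Wellner (1996). If a suitably measurable class has envelope $F$ and polynomial uniform covering numbers relative to $F$, then the expected supremum of $|P_n-P|$ over it is at most $C\|F\|_{P,2}/\sqrt n$.

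For each fixed $s$ and $j$, the function $m_\theta$ is bounded and Lipschitz in $\theta$. The indicators in $D_n$ are those of a VC class, namely intersections of rectangles with two half-spaces. An envelope is
$$
F=C\cdot1\Big\{\min_j\big|(X_3-X_2)^\top\gamma_0+g_0(S_11j)-g_0(S_10)\big|\le Cr\Big\},
$$
where $\theta_0=(\gamma_0,g_0)$, and $\|F\|_{P,2}^2\le Cr$. Because $F$ is a multiple of an indicator, covering numbers relative to $F$ remain polynomial. Thus
$$
EZ_r\le C\sqrt{r/n}\,/b_n=C\sqrt{rb_n}.
$$

*Step 4: conclusion.* If $r/2<|\hat\theta-\theta_0|\le r$, then (8) and the definition of $\hat\theta$ give
$$
cr/2-Cb_n\le D(\hat\theta)\le D(\theta_0)+b_n+2Z_r.
$$
When $r/b_n$ is large, this forces $Z_r\ge cr/8$. By Markov's inequality, that event has probability at most $C\sqrt{b_n/r}$. Summing over $r=2^lKb_n$, $l\ge1$, proves the bound for large $K$. Increasing $C$ covers the remaining $K\ge1$. ∎

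**Proof of Theorem 4.2.** Apply Lemma A.2 with $v=u_{\theta'}$ and $\varepsilon=c'\varepsilon_n$, where $c'$ is small and $c$ is chosen so that $\|v-u\|_\infty\le\varepsilon$. Keep the distribution of $W$ unchanged. The resulting $P'$ lies in $\mathcal P$, and for some $c_1>0$,
$$
\chi^2(P',P)\le C\varepsilon^2\,P\left(\|G(W)^{-1}\|>c_1/\varepsilon\right). \tag{9}
$$
By assumption, distinct histories of equal length have indices bounded away from each other.

First let $T=3$, with the four numbers distinct. By Theorem 3.4(i), $|\det G|$ is at least a constant times the distance from $(X_3-X_2)^\top\gamma$ to these four numbers. This variable has a bounded density given $S_1$, and $\|G^{-1}\|\le C/|\det G|$. The probability in (9) is therefore at most $C\varepsilon$.

For general $T$, the $\xi_h$ are a.s. distinct. Partial fractions express each $\kappa A^r$, $r<N$, as a bounded constant plus a linear combination of the functions $1/(1+\xi_hA)$. The coefficient of $1/(1+\xi_hA)$ is
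$$
(-1/\xi_h)^r\prod_{h'\ne h}(1-\xi_{h'}/\xi_h)^{-1}.
$$
By Proposition 3.1, $1/(1+\xi_hA)$ is a linear combination of the entries of $f$ with bounded coefficients, and so is the constant. Hence
$$
\|G^{-1}\|\le C\max_h\prod_{h'\ne h}|u_h-u_{h'}|^{-1}.
$$
Fix $h$, belonging to period $t$. For each period $t'\ne t$, let $\zeta_{t'}$ be the distance from $u_h$ to the nearest index of period $t'$. Then $\prod_{h'\ne h}|u_h-u_{h'}|$ is at least a constant times $\prod_{t'\ne t}\zeta_{t'}$. Given $(S_1,X_t)$, these $T-1$ variables are bounded and have a bounded joint density. So the probability in (9) is at most $C\varepsilon\log^{T-2}(1/\varepsilon)$.

In both cases $n\chi^2(P',P)\le1/2$ for all $n\ge3$ once $c'$ is small. Pinsker's inequality gives $\|P^n-P'^n\|_{TV}^2\le n\chi^2(P',P)/2\le1/4$. ∎
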